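# Output-Linear Listing of Hypercliques and Cyclic Patterns

Claude

*Autonomous unpublished manuscript*

## or: Thin Products of Many Tensors

**Abstract.** We study the problem of listing all $t$ occurrences of a fixed pattern in an $n$-vertex graph or hypergraph. Our main result is that, for all constants $k>h\ge2$, the $k$-cliques of an $h$-uniform hypergraph can be listed in expected time
$$\left(n^{(1-c_h)k}+t\right)n^{o(1)},\qquad c_h=2^{-O(h)}.$$
This is optimal up to the factor $n^{o(1)}$ whenever $t\ge n^{(1-c_h)k}$. It assumes no hardness hypothesis and does not assume $\omega=2$.

The result extends in two directions. Every pattern graph with a cycle, of treewidth $\tau$, can be listed in time $(n^{\tau+1-\varepsilon}+t)n^{o(1)}$, where $\varepsilon>0$ depends only on $\tau$. The $k$-sets covered by any list of $\Delta$ sets of size $\ell$ can be listed in time $(\Delta^{k/\ell-\eta}+t)\Delta^{o(1)}$ for some $\eta>0$, which includes all Loomis–Whitney joins.

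The main tool extends Coppersmith's theorem on thin matrix products to products of any constant number of tensors: an inner dimension of $n^{\delta}$ costs only a factor $n^{o(1)}$. It also improves the saving in the exponent of $k$-hyperclique counting from $2^{-\Theta(2^k)}$ to $2^{-O(k)}$.

## 1 Introduction

Listing the occurrences of a small pattern is a basic task in graph algorithms, and it is the same task as evaluating a join in a database. Exhaustive search lists the $k$-cliques of an $n$-vertex graph in $O(n^k)$ time. Given a list of $\Delta$ cliques of size $\ell$, worst-case optimal join algorithms take $\tilde O(\Delta^{k/\ell})$ time [NPRR18]. These bounds match the largest possible output. When the output is smaller, one would like the running time to be proportional to its actual size $t$. We call such a running time *output-linear*.

Björklund, Pagh, Vassilevska Williams and Zwick [BPVZ14] gave output-sensitive algorithms for triangles. Dalirrooyfard, Mathialagan, Vassilevska Williams and Xu [DMVX24] extended them to all cliques. If the matrix multiplication exponent $\omega$ is $2$ and $t$ is large, their algorithm lists the $k$-cliques of a graph from its $\Delta$ cliques of size $\ell$ in time
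$$\tilde O\left(t\cdot\left(\Delta^{k/\ell}/t\right)^{\frac{2}{k(k-\ell)}}\right).\tag{1}$$
They proved this optimal under the Exact-$k$-Clique hypothesis. Under that hypothesis, each clique has polynomial cost unless the output is essentially as large as it can be.

Alman and Vassilevska Williams [AV26] have since refuted the hypothesis. Their algorithm computes selected entries of a thin matrix product. Both it and the simplification in [KL26] still spend a positive power of the inner dimension on each requested entry.

For $h$-uniform hypergraphs with $h\ge3$, even detecting a $k$-clique was conjectured to require $n^{k-o(1)}$ time [LVW18]. Fischer [Fis26] and Alman, Li, Pant, Pratt and Williams [ALPPW26] recently showed how to count hypercliques in $O(n^{k-\varepsilon})$ time. Recursive subdivision turns a counting algorithm into a listing algorithm, but the result has the same form as (1): each hyperclique costs a positive power of $n^k/t$.

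> **Question 1.** Can cliques and hypercliques be listed in output-linear time when $t$ is polynomially smaller than its maximum?

Cliques are only one family of patterns. For a pattern of treewidth $\tau$, dynamic programming followed by Yannakakis's algorithm [Yan81] takes $O(n^{\tau+1}+t)$ time. Better bounds are known for special patterns, such as short even cycles. For general patterns, the exponent $\tau+1$ was supported by conditional lower bounds that rested on hypotheses now refuted [BS21].

> **Question 2.** Does every cyclic pattern have an output-linear listing algorithm that beats its treewidth bound?

### 1.1 Our Contributions

We answer both questions positively. Throughout, let
$$\delta_q=2^{-10q-1},\qquad \varepsilon_h=\delta_{h+1}/4,\qquad \theta_{k,h}=\varepsilon_h\left\lfloor\frac{k}{h+1}\right\rfloor .$$

| | Result | Reference |
|---|---|---|
| **Listing** | Hypercliques in output-linear time | Theorem 1.1 |
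| | All cyclic patterns below the treewidth bound | Theorem 1.2 |
| | Cliques from lists of smaller sets | Theorem 1.3 |
| **Algebra** | Thin $q$-wise products in output-linear time | Theorem 1.4 |
| **Counting** | Singly exponential savings for hypercliques | Theorem 1.5 |
| **Weights** | Zero-weight hypercliques and Max-$h$-SAT | Section 6 |

**Optimal listing of many hypercliques.** A $k$-clique in an $h$-uniform hypergraph is a set of $k$ vertices all of whose $h$-subsets are hyperedges.

**Theorem 1.1.** *Fix $k>h\ge2$. A Las Vegas algorithm lists all $t$ cliques of size $k$ in an $n$-vertex $h$-uniform hypergraph in expected time*
$$\left(n^{k-\theta_{k,h}}+t\right)n^{o(1)}.$$
*The same bound holds for listing a prescribed number $t$ of them.*

**All cyclic patterns.** A *pattern* is a hypergraph $H$. An input assigns a relation $R_e\subseteq[n]^e$ to each hyperedge $e$. A *solution* is a point of $[n]^{V(H)}$ that satisfies all the relations.

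**Theorem 1.2.** *Fix a pattern $H$ of treewidth $\tau\ge2$ whose hyperedges have at most $\tau$ vertices. Its $t$ solutions can be listed in expected time*
$$\left(n^{\tau+1-\varepsilon_\tau}+t\right)n^{o(1)}.$$
*If $H$ is any graph with a cycle, its $t$ copies in an $n$-vertex graph can be listed within the same bound, with high probability.*

The condition on hyperedge sizes only excludes inputs that may themselves have size $n^{\tau+1}$.

**Listing from smaller sets.** A family $L$ of $\ell$-sets *covers* a $k$-set if it contains all of its $\ell$-subsets.

**Theorem 1.3.** *Fix $k>\ell\ge2$ and put $\eta=\theta_{k,\ell}/(2\ell^3)$. Given any family of $\Delta$ sets of size $\ell$, the $t$ covered $k$-sets can be listed in expected time*
$$\left(\Delta^{k/\ell-\eta}+t\right)\Delta^{o(1)}.$$

The problem of [DMVX24] is the case where the family consists of the $\ell$-cliques of a graph. There, Theorem 1.3 removes the polynomial factor from (1) for $t\ge\Delta^{k/\ell-\eta}$. The case $\ell=k-1$ is the Loomis–Whitney join, for which [ALPPW26] obtained faster detection and counting.

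**Thin products of many tensors.** For $x=(x_1,\dots,x_q)$, let $x_{-j}$ be $x$ with its $j$-th coordinate deleted. The *$q$-wise product* of tables $A_1,\dots,A_q$, with inner dimension $D$, is
$$F(x)=\sum_{\kappa\in[D]}\ \prod_{j=1}^q A_j(x_{-j},\kappa),\qquad x\in[n_1]\times\dots\times[n_q].\tag{2}$$

**Theorem 1.4.** *Fix $q\ge2$. Let $n=\min_j n_j$ and $M=\prod_j n_j\le n^{O(1)}$. If $D\le n^{\delta_q}$ and the tables have polynomially bounded integer entries, then all $M$ entries of $F$ can be computed deterministically in time $M\cdot n^{o(1)}$.*

For $q=2$ this is Coppersmith's theorem [Cop82], with a weaker constant. For $q\ge3$, the results of [ALPPW26, Fis26] save a small power of $D$ over the trivial time $MD$. Theorem 1.4 saves the whole factor $D$, which is what output-linear listing needs.

**Faster counting.**

**Theorem 1.5.** *For fixed $k>h\ge2$, the $k$-cliques of an $h$-uniform hypergraph can be counted deterministically in time $n^{k-\theta_{k,h}+o(1)}$.*

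For $h=k-1$ the saving is $2^{-O(k)}$, compared with $2^{-\Theta(2^k)}$ in [ALPPW26]. For small $k$, the earlier counting algorithms have better constants than ours.

**What we do not prove.** Our savings are small, and we have not optimized them. We do not determine the complexity of listing when $t$ is below our thresholds. We also do not improve on the submodular width bound for general patterns in sparse inputs.

### 1.2 Our Techniques

**Symmetrizing over a code.** Write the coordinates of $x$ in binary, so that each factor of (2) ignores some bit positions. For a group $G$ of permutations of the positions and any functions $A$ and $Y$,
$$A\cdot Y=A\cdot\sum_{g\in G}Y\circ g\ -\ \sum_{g\in G\setminus\{\mathrm{id}\}}A\cdot(Y\circ g).\tag{3}$$
The first sum is constant on the orbits of $G$, so it has far fewer entries than $Y$.

To make the second sum simpler too, we pair positions ignored by $A$ with positions ignored by a factor $W$ of $Y$. We let $G$ exchange these pairs according to the words of an error-correcting code. Every nonidentity element then exchanges a constant fraction of the pairs. Hence $A$ and $W\circ g$ ignore many common positions and can be merged into one factor.

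For a single exchange, (3) is a variant of the swap identity in [Fis26, ALPPW26]. The idea of evaluating different terms in different orders comes from those papers. They point out related identities in the recent refutations of the Exponential Time Hypothesis, and the cancellation is in the spirit of Pan's trilinear aggregation [Pan78]. What we add is the use of a code, which gives a polynomial compression and simplifies every remaining term in one step.

**Paying for the output only once.** Identity (3) creates polynomially many terms, so we cannot afford a pass over the output for each. We therefore confine all exchanges to a small set $S$ of positions, and reserve for each original factor a much larger set of ignored positions that is never moved. All terms of one kind can then be stacked into a single family of matrix products.

The inner dimension of these products is only slightly smaller than one of the outer dimensions. The recent rectangular bounds of [Uzn26, AvdBZ26], which build on OpenAI's proof of $\omega\le9/4$ [Ope26], show that such products take output-linear time.

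**From products to listing.** We cut the search space into $K$ slabs, shift each slab randomly, and add the slabs together. This hashes the solutions into $n^k/K$ buckets, much as in compressed matrix multiplication [Pag13]. A shifted factor still ignores the same coordinate, so the table of buckets is itself a thin product, with the slab number as its inner index. Theorem 1.4 computes it at cost $n^{o(1)}$ per bucket.

### 1.3 Organization

Section 2 collects the tools we use. Section 3 proves Theorems 1.4 and 1.5. Section 4 proves Theorem 1.1, and Section 5 extends it to Theorems 1.2 and 1.3. Section 6 treats weights.

## 2 Preliminaries

**Notation.** We use the word RAM with $O(\log n)$-bit words, and logarithms have base two. A factor $n^{o(1)}$ means that for every fixed $\xi>0$ there is an algorithm in which this factor is $O(n^\xi)$. Tables need not be stored: a procedure that returns an entry in polylogarithmic time suffices. We may pad each side of (2) to a power of two by setting the new table entries to zero.

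**Matrix multiplication.** Let $\omega(a,b,c)$ be the exponent of multiplying an $N^a\times N^b$ matrix by an $N^b\times N^c$ matrix. It is symmetric in its arguments. This is the only recent result that our proofs use.

**Theorem 2.1** ([Uzn26]; over every field, [AvdBZ26, Theorem 1.2]). *If $0\le c\le b\le1$ and $c\le b/(1+b)$, then $\omega(1,b,c)=1+b$.*

We apply it over $\mathbb Q$. As usual, after clearing the denominators of a fixed bilinear algorithm, its recursive application to polynomially bounded integers uses only $O(\log N)$-bit integers.

### 2.1 Problem Definitions

Let $P$ be a finite set of *positions*. A function on $\{0,1\}^P$ *ignores* $T\subseteq P$ if its value does not depend on the bits in $T$.

Cliques become products by the usual grouping of variables [NP85]. Let $k>h$, and consider a conjunction of conditions on $x\in[n]^k$, each involving at most $h$ coordinates. Split the coordinates into $h+1$ blocks, each of size at least $\lfloor k/(h+1)\rfloor$. Every condition avoids some block, and we assign it to one such block. Let $A_j$ be the indicator of the conditions assigned to block $j$. The indicator of the conjunction is then an $(h+1)$-wise product with
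$$D=1,\qquad M=n^k,\qquad \min_j n_j\ge n^{\lfloor k/(h+1)\rfloor}.\tag{4}$$
For $k$-cliques, we use the hyperedge conditions together with $x_1<x_2<\dots<x_k$. Each clique then corresponds to exactly one nonzero entry, of value $1$.

### 2.2 Basic Tools

**Lemma 2.2.** *Let $\gamma\ge1$ and $m\ge6\gamma$, and fix $m$ disjoint pairs of positions. There is a group $G$ of $2^\gamma$ maps, each exchanging the two bits in some of the pairs, such that:*

1. *every nonidentity element exchanges at least $m/4$ pairs;*
2. *$G$ has at most $2^{2m-\gamma+1}$ orbits on the assignments to the $2m$ positions.*

*The group and its orbits can be computed in time $2^{3m}m^{O(1)}$.*

*Proof.* A Hamming ball of radius $m/4$ in $\mathbb F_2^m$ has at most $2^{0.82m}$ points, and $\gamma<0.18m$. So we can greedily choose $\gamma$ vectors, each at distance at least $m/4$ from the span of the earlier ones. They span a linear code of dimension $\gamma$ and distance at least $m/4$.

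Let a codeword exchange the pairs in its support. These maps form a group satisfying (1). A codeword of weight $w$ fixes $2^{2m-w}$ assignments, so by Burnside's lemma the number of orbits is at most
$$2^{2m-\gamma}\left(1+2^{\gamma-m/4}\right)\le2^{2m-\gamma+1}.$$
Exhaustive search gives the running time. ∎

**Lemma 2.3** ([NPRR18]; see also [DMVX24, Section 2.2]). *For fixed $k>\ell\ge1$, the $k$-sets covered by a family $L$ of $\ell$-sets can be listed in time $\tilde O(|L|^{k/\ell})$.*

## 3 Thin Products and Counting

### 3.1 General Framework

Fix $q\ge2$ and put $\sigma=32^q$. Let $\lambda\ge1$ be an integer, which will be proportional to $\log n$. For $1\le r\le q-1$, define
$$d_r=4^{\,q-1-r}\lambda,\qquad u_r=8^{\,r-1}4^q\lambda .$$
We use the following immediate consequences:
$$d_r\ge\lambda,\qquad u_1\ge d_1+\lambda,\qquad 2u_{q-1}\le\sigma\lambda,\tag{5}$$
$$d_{r-1}=4d_r,\qquad u_{r-1}=u_r/8,\qquad u_r/2\ge18d_r\qquad(r\ge2).\tag{6}$$

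In this section all position sets have size $O(\lambda)$. All given functions have $O(\lambda)$-bit integer values and can be evaluated in time $\lambda^{O(1)}$.

**Definition 3.1.** An *instance of order $r$* on a position set $P$ consists of the following.

- Pairwise disjoint sets $S,Z_1,\dots,Z_r\subseteq P$. Each $Z_i$ has size $\sigma^2\lambda$, and $|S|\le\sigma\lambda$ is a multiple of $\lambda$.
- Pairwise disjoint sets $V_2,\dots,V_r\subseteq S$ with $|V_i|=u_i/2$.
- At most $2^{d_r}$ *terms*, each a product $W\cdot A_1\cdots A_r$ of functions on $\{0,1\}^P$.

In every term, $A_i$ ignores $Z_i$, and for $i\ge2$ it also ignores $V_i$. The function $W$ ignores a specified set
$$U\subseteq S\setminus(V_2\cup\dots\cup V_r),\qquad |U|=u_r .$$
The functions and the set $U$ may differ from term to term. To *evaluate* the instance is to compute the sum of its terms at all $2^{|P|}$ points.

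The next lemma is the only place where we use fast matrix multiplication.

**Lemma 3.2.** *Let $S,Z\subseteq P$ be disjoint, where $|Z|=\sigma^2\lambda$ and $|S|\le\sigma\lambda$ is a multiple of $\lambda$. For each $\kappa$ in an index set, suppose we are given:*

- *a function $A_\kappa$ that ignores $Z$;*
- *a partition of $\{0,1\}^S$ into classes;*
- *a function $B_\kappa$ that depends on the bits in $S$ only through their class.*

*If the partitions have at most $2^{|S|-\lambda}$ classes in total, then $\sum_\kappa A_\kappa B_\kappa$ can be computed at all points in time $2^{|P|+o(\lambda)}$.*

*Proof.* Write a point as $(s,z,y)$, where $s\in\{0,1\}^S$, $z\in\{0,1\}^Z$, and $y$ holds the remaining bits. For each $y$, define matrices
$$L_y[s,(\kappa,C)]=A_\kappa(s,y)\cdot\mathbf 1[s\in C],\qquad R_y[(\kappa,C),z]=B_\kappa(C,z,y),$$
where $C$ ranges over the classes of the partition for $\kappa$. The $(s,z)$ entry of $L_yR_y$ is the required sum at $(s,z,y)$.

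After padding, the three dimensions are $2^{|S|}$, $2^{|S|-\lambda}$ and $2^{|Z|}$. Put $b=|S|/|Z|\le1/\sigma$ and $c=(|S|-\lambda)/|Z|$. Then
$$c=b-\sigma^{-2}\le b-b^2\le\frac{b}{1+b}.$$
By Theorem 2.1, the product takes time $2^{|S|+|Z|+o(\lambda)}$. The $o(\lambda)$ term is uniform, since $(b,c)$ takes only finitely many values for fixed $q$. Both input matrices are no larger than their product, so forming them fits in the same bound. Summing over the $2^{|P|-|S|-|Z|}$ values of $y$ completes the proof. ∎

### 3.2 Algorithm

**Algorithm 1: evaluating an instance of order $r$.**

1. If $r=1$, apply Lemma 3.2 with $Z=Z_1$. For each term $WA_1$, take $A_\kappa=A_1$ and $B_\kappa=W$, with classes given by the bits in $S\setminus U$. Return the result.
2. Otherwise put $m=u_r/2$ and $\gamma=3d_r$. For each term, do the following.
   - Split its set $U$ into halves $U'$ and $U''$, and pair the positions of $U'$ with those of $V_r$.
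   - Let $G$ be the group from Lemma 2.2 for these pairs.
   - Write $Y=W A_1\cdots A_{r-1}$ and $\bar Y=\sum_{g\in G}Y\circ g$.
3. For each term and each orbit of $G$ on $\{0,1\}^{U'\cup V_r}$, fix these bits to a representative of the orbit. Recursively compute $\bar Y$ on all assignments to the other positions.
4. Use Lemma 3.2 with $Z=Z_r$ to compute $F_{\rm sym}=\sum_{\rm terms}A_r\bar Y$.
5. With a single recursive call, compute
$$F_{\rm mer}=\sum_{\rm terms}\ \sum_{g\ne\mathrm{id}}\big(A_r\cdot(W\circ g)\big)\prod_{i<r}(A_i\circ g).$$
6. Return $F_{\rm sym}-F_{\rm mer}$.

**Proposition 3.3.** *Algorithm 1 evaluates an instance of order $r$ in time $2^{|P|+o(\lambda)}$.*

*Proof.* We use induction on $r$. For $r=1$, the total number of classes is at most $2^{d_1+|S|-u_1}\le2^{|S|-\lambda}$ by (5), so Lemma 3.2 applies.

Let $r\ge2$. By (6), $m\ge6\gamma$, so Lemma 2.2 applies in Step 2.

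**Correctness.** Applying (3) with $A=A_r$ to every term shows that the answer is $F_{\rm sym}-F_{\rm mer}$. It remains to check the hypotheses of the calls in Steps 3–5.

An element $g\in G$ moves only bits in $U'\cup V_r$. This set is disjoint from $U''$, from every $Z_i$, and from $V_2,\dots,V_{r-1}$. Therefore:

> (∗) For $i<r$, the function $A_i\circ g$ ignores $Z_i$, and also $V_i$ if $i\ge2$. The function $W\circ g$ ignores $U''$.

*Step 3.* Once the bits in $U'\cup V_r$ are fixed, $\bar Y$ is a sum of $2^\gamma\le2^{d_{r-1}}$ products
$$(W\circ g)\prod_{i<r}(A_i\circ g)$$
on the position set $P\setminus(U'\cup V_r)$. Replace $S$ by $S\setminus(U'\cup V_r)$, whose size is still a multiple of $\lambda$. Take any $u_{r-1}$ positions of $U''$ as the new set $U$. By (∗), this is an instance of order $r-1$.

*Step 4.* Since $G$ is a group, $\bar Y\circ g=\bar Y$ for all $g\in G$. So $\bar Y$ depends on the bits in $S$ only through their $G$-orbit, and Step 3 has tabulated all of its values.

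For each term, use the orbits on $\{0,1\}^S$ as classes. There are at most $2^{|S|-\gamma+1}$ of them. Over all terms, the number of classes is at most
$$2^{d_r+|S|-\gamma+1}=2^{|S|-2d_r+1}\le2^{|S|-\lambda}.$$
Each $A_r$ ignores $Z_r$, so Lemma 3.2 applies.

*Step 5.* Let $g\ne\mathrm{id}$. It exchanges at least $m/4=u_{r-1}$ pairs $(p,p')$ with $p\in U'$ and $p'\in V_r$. For each such pair, the bit at $p'$ is moved to $p$, which $W$ ignores. Hence $W\circ g$ ignores $p'$.

The function $A_r$ ignores all of $V_r$. So the merged factor $A_r\cdot(W\circ g)$ ignores $u_{r-1}$ positions of $V_r$, and $V_r\subseteq S\setminus(V_2\cup\dots\cup V_{r-1})$. Take this factor as the new $W$ and these positions as its set $U$.

There are at most $2^{d_r+\gamma}=2^{d_{r-1}}$ terms. By (∗), they form an instance of order $r-1$ on $P$.

**Runtime analysis.** The new factors are not stored. Each is evaluated by permuting bits and multiplying at most two old values. The recursion has depth less than $q$, so evaluation continues to take $\lambda^{O(1)}$ time, and all integers have $O(\lambda)$ bits.

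Step 2 takes at most $2^{d_r+3m}\lambda^{O(1)}\le2^{3\sigma\lambda}\lambda^{O(1)}$ time. This is within the bound because $|P|\ge\sigma^2\lambda$.

Step 3 makes at most $2^{d_r+2m-\gamma+1}$ calls, each on $|P|-2m$ positions. By induction, their total cost is
$$2^{d_r+2m-\gamma+1}\cdot2^{|P|-2m+o(\lambda)}=2^{|P|-2d_r+1+o(\lambda)}.$$
Step 4 costs $2^{|P|+o(\lambda)}$ by Lemma 3.2. Step 5 costs the same by induction. ∎

*Proof of Theorem 1.4.* Pad the sides to powers of two. Let $P$ be the set of bit positions of $x$, so that $2^{|P|}=O(M)$. Put $\lambda=\lfloor\delta_q\log n\rfloor$. We may assume $\lambda\ge1$, since otherwise $M$ is bounded.

We have $D\le2\cdot2^\lambda$. By splitting the sum in two, we may assume $D\le2^\lambda=2^{d_{q-1}}$.

Since $\delta_q=1/(2\sigma^2)$, each coordinate has at least $2\sigma^2\lambda$ bits. For $i\le q-1$, choose $Z_i$ among the bits of $x_i$. For $2\le i\le q-1$, also choose $V_i$ among the bits of $x_i$, disjoint from $Z_i$. Choose $U$ among the bits of $x_q$. All these sets have the sizes required by Definition 3.1 for $r=q-1$.

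Let $S=U\cup V_2\cup\dots\cup V_{q-1}$. Its size is a multiple of $\lambda$ and is at most $2u_{q-1}\le\sigma\lambda$. With $W=A_q$ and one term for each $\kappa$, formula (2) is an instance of order $q-1$. Proposition 3.3 evaluates it in time $Mn^{o(1)}$. ∎

### 3.3 Counting

Let $n$ and $M$ be as in Theorem 1.4, with all sides powers of two, and suppose $D\le n^{\delta_q/4}$. Let $K\le n^{\delta_q/4}$ be a power of two.

Write $x=(a,y)$, where $a\in\{0,\dots,K-1\}$ consists of the leading $\log K$ bits of $x_1$. The string $y$ holds all the other bits and takes $M/K$ values. For arbitrary strings $s_0,\dots,s_{K-1}$ of the same length as $y$, define
$$T_e(y)=\sum_{a=0}^{K-1}a^e\,F(a,\,y\oplus s_a),\qquad e\in\{0,1,2\},\tag{7}$$
with the convention $0^0=1$.

**Lemma 3.4.** *The tables $T_0,T_1,T_2$ can be computed in time $(M/K)\,n^{o(1)}$.*

*Proof.* Substitute (2) into (7) and absorb $a^e$ into the first factor. For fixed $(a,\kappa)$, the $j$-th factor still ignores the $j$-th coordinate of $y$, because the shift acts separately on each coordinate. So $T_e$ is a $q$-wise product with inner index $(a,\kappa)$.

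Its smallest side is at least $n/K\ge\sqrt n$. Its inner dimension is $KD\le(\sqrt n)^{\delta_q}$. Theorem 1.4 applies. ∎

Since $\sum_yT_0(y)=\sum_xF(x)$, taking $K$ as large as allowed and all shifts zero gives the following.

**Corollary 3.5.** *If $D\le n^{\delta_q/4}$, then $\sum_xF(x)$ can be computed deterministically in time $Mn^{-\delta_q/4+o(1)}$.*

Theorem 1.5 follows by applying this to (4) with $q=h+1$. Reading the hypergraph takes $O(n^h)$ time, which is within the bound.

## 4 Optimal Listing for Inputs with Many Cliques

We prove a more general statement, which also covers the weighted problems of Section 6.

**Theorem 4.1.** *In the setting of Theorem 1.4, suppose that the tables are nonnegative and $D\le n^{\delta_q/4}$. A Las Vegas algorithm lists the $t$ nonzero entries of $F$, with their values, in expected time*
$$\left(Mn^{-\delta_q/4}+t\right)n^{o(1)}.$$
*It need not know $t$ in advance.*

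### 4.1 Algorithm

Let $K_0$ be the largest power of two that is at most $n^{\delta_q/4}$.

**Algorithm 2: listing the nonzero entries of $F$.**

1. Compute $\sum_xF(x)$ by Corollary 3.5, and create an empty dictionary.
2. For $K=K_0,K_0/2,\dots,1$, repeat the following $\lceil3\log M\rceil$ times.
   - Choose the shifts $s_a$ independently and uniformly, and compute $T_0,T_1,T_2$.
   - For every $y$ with $T_0(y)>0$ and $T_0(y)T_2(y)=T_1(y)^2$, put $a=T_1(y)/T_0(y)$. Record the point $(a,y\oplus s_a)$ with value $T_0(y)$, unless it is already recorded.
   - If the recorded values add up to $\sum_xF(x)$, output the dictionary and stop.

**Correctness.** We use the moment test for a single nonzero entry, as in sparse nonnegative convolution [BFN22]. For fixed $y$, write $f_a=F(a,y\oplus s_a)\ge0$. Then
$$T_0(y)T_2(y)-T_1(y)^2=\sum_{a<a'}f_af_{a'}(a-a')^2 .$$
So the test passes exactly when one $f_a$ is positive and all the others vanish. In that case the recorded point and value are correct.

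All nonzero values are positive, so the stopping condition holds exactly when every nonzero entry has been found. At $K=1$, one round finds them all.

### 4.2 Analysis

A nonzero entry $(a,y)$ is placed in bucket $y\oplus s_a$. Two entries with the same $a$ never share a bucket. Two entries with different values of $a$ share one with probability $K/M$. Hence, if $tK\le M/2$, each nonzero entry is recovered in a given round with probability at least $1/2$.

Let $K^*$ be the largest value tried that satisfies $tK^*\le M/2$, or $K^*=1$ if there is none. Then
$$M/K^*=O(M/K_0+t).$$
By Lemma 3.4, all rounds up to and including those for $K^*$ cost $(M/K^*)n^{o(1)}$.

The probability that some entry is still missing after these rounds is at most $tM^{-3}\le M^{-2}$. All remaining rounds together cost $Mn^{o(1)}$, so they contribute negligibly to the expectation. This proves Theorem 4.1. ∎

*Proof of Theorem 1.1.* To list all cliques, apply Theorem 4.1 to (4) with $q=h+1$.

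Now suppose that a prescribed number $t$ of cliques is requested. First count the cliques, and list them all if there are at most $t$.

Otherwise, consider the condition that $x\in[n]^k$ lexicographically precedes a given tuple $b$. It is a disjoint union of $k$ conjunctions of unary conditions. Adding it to (4) therefore gives a product with inner dimension $k$.

Binary search with Corollary 3.5 finds a tuple $b$ that is preceded by exactly $t$ cliques. Theorem 4.1 then lists them. ∎

## 5 Extending the Algorithm to Other Inputs

### 5.1 Listing from Smaller Sets

We separate vertices by degree, as in [AYZ97, DMVX24].

*Proof of Theorem 1.3.* Let $L$ be the given family, and put $\theta=\theta_{k,\ell}$ and $\xi=\theta/(2k\ell)$. The degree $\deg(v)$ is the number of sets of $L$ that contain $v$. Call $v$ *light* if $\deg(v)\le d$, where
$$d=\Delta^{(\ell-1)/\ell-\xi}.$$

For each light $v$, delete $v$ from the sets that contain it. Apply Lemma 2.3 to list the $(k-1)$-sets covered by the resulting family of $(\ell-1)$-sets. Add $v$ to each of them, and test whether $L$ covers the result. This finds every covered $k$-set with a light vertex, at most $k$ times each. Up to logarithmic factors, the cost is
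$$\sum_{v\text{ light}}\deg(v)^{\frac{k-1}{\ell-1}}\le\ell\Delta\cdot d^{\frac{k-\ell}{\ell-1}}=O\left(\Delta^{\frac k\ell-\xi\frac{k-\ell}{\ell-1}}\right).$$
Since $(k-\ell)/k\ge1/(\ell+1)$, the saving in this exponent is at least $\theta/(2\ell^3)=\eta$.

At most $\ell\Delta/d=\ell\Delta^{1/\ell+\xi}$ vertices are not light. Apply Theorem 1.1 to the $\ell$-uniform hypergraph that $L$ induces on them. Its additive term has exponent
$$\left(\frac1\ell+\xi\right)(k-\theta)\le\frac k\ell-\frac\theta\ell+\xi k=\frac k\ell-\frac{\theta}{2\ell}\le\frac k\ell-\eta$$
in $\Delta$. Adding the two costs proves the theorem. ∎

### 5.2 Listing Cyclic Patterns

*Proof of Theorem 1.2.* Fix a tree decomposition of $H$ whose bags have size at most $\tau+1$, and in which no bag is contained in an adjacent bag. Assign each relation to a bag that contains its hyperedge.

**Computing the messages.** For adjacent bags $B$ and $B'$, define a Boolean table $\mu_{B\to B'}$ on $[n]^{B\cap B'}$. It records whether an assignment extends to satisfy all relations assigned to the $B$ side of the tree edge $BB'$.

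To compute it, multiply the indicators of the relations assigned to $B$ and the messages entering $B$ from neighbors other than $B'$. Then sum over the variables in $B\setminus B'$ and test for positivity. The usual two passes over the tree compute all messages in this way.

If $|B|\le\tau$, one message takes $O(n^\tau)$ time. Suppose that $|B|=\tau+1$. Each factor involves at most $\tau$ variables, so we can group the factors as $\prod_{u\in B}F_u$, where $F_u$ ignores $x_u$. Choose $v\in B\setminus B'$. Then
$$\sum_{x_v}\prod_{u\in B}F_u=F_v\cdot\sum_{x_v}\prod_{u\in B\setminus\{v\}}F_u .$$
The last sum is a $\tau$-wise product with inner dimension $n$. Split the range of $x_v$ into blocks of size $\lfloor n^{\delta_\tau}\rfloor$, and apply Theorem 1.4 to each block. This costs $n^{\tau+1-\delta_\tau+o(1)}$, and $\delta_\tau>\varepsilon_\tau$. Summing out the other variables of $B\setminus B'$ costs $O(n^\tau)$.

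**Listing the bags.** For a bag $B$, consider the product of its assigned relations and all of its incoming messages. Its support is exactly the projection of the solution set onto $B$, so it has at most $t$ elements.

If $|B|\le\tau$, list the support by exhaustive search. Otherwise, group the factors as above to obtain a $(\tau+1)$-wise product with $D=1$. Theorem 4.1 lists its support in expected time $(n^{\tau+1-\varepsilon_\tau}+t)n^{o(1)}$.

**Assembling the solutions.** Root the tree, and index each list by the variables it shares with its parent. Each list is a projection of the solution set. So every consistent choice of tuples on a rooted subtree extends to a solution, and backtracking never reaches a dead end. It produces all solutions in $\tilde O(1+t)$ time, as in [Yan81].

**Copies of a graph.** If the graph $H$ has a cycle, then $\tau\ge2$, so the condition on hyperedge sizes holds. We use color coding [AYZ95]. Color each host vertex with a uniformly random vertex of $H$, and require $x_v$ to have color $v$.

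Every solution is then an embedding of $H$, and each copy of $H$ accounts for $O(1)$ embeddings. A fixed embedding survives the coloring with constant probability. Repeating $O(\log n)$ times and removing duplicates lists all copies with high probability. ∎

## 6 Weighted Hypercliques

The inner index in Theorem 4.1 can also enforce a condition on total weight. Fischer [Fis26] notes that faster counting gives faster zero-weight clique detection when $k>2h$. We obtain output-linear listing for every $k>h$.

**Theorem 6.1.** *Fix $k>h\ge2$, and let the hyperedges of an $h$-uniform hypergraph have polynomially bounded integer weights. Its $t$ cliques of size $k$ and total weight zero can be listed in expected time*
$$\left(n^{k-\theta_{k,h}/h}+t\right)n^{o(1)}.$$

*Proof.* Use the grouping (4). Let $w_j(x_{-j})$ be the total weight of the hyperedges assigned to block $j$. Put $Q=\frac12n^{\theta_{k,h}/h}$, and choose a uniformly random prime $p\in[Q,2Q]$.

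Let the inner index range over the tuples $(\rho_1,\dots,\rho_{h+1})\in\mathbb Z_p^{h+1}$ with sum zero. Multiply the $j$-th table by $\mathbf 1[w_j\equiv\rho_j\pmod p]$. The inner dimension is $p^h\le n^{\theta_{k,h}}$, as Theorem 4.1 requires. The nonzero entries are exactly the cliques whose weight is divisible by $p$.

A nonzero polynomially bounded integer has $O(1)$ prime divisors that are at least $Q$. There are $\Omega(Q/\log n)$ choices for $p$. So the expected number of listed cliques of nonzero weight is $\tilde O(n^k/Q)$. We discard these by computing the weight of each listed clique. ∎

**Corollary 6.2.** *Fix $h\ge2$ and put $c=\varepsilon_h/(h+1)=2^{-O(h)}$. Given an $h$-CNF formula with $N$ variables and polynomially many clauses, and a threshold $R$, the assignments that satisfy at least $R$ clauses can be counted in time $2^{(1-c)N+o(N)}$. If there are $t$ of them, they can be listed in expected time $(2^{(1-c)N}+t)\,2^{o(N)}$.*

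*Proof.* Split the variables into $h+1$ nearly equal blocks, and assign each clause to a block that it avoids, as in [LVW18]. Let $w_j(x_{-j})$ count the satisfied clauses assigned to block $j$.

Let the inner index range over the polynomially many possible tuples $(\rho_1,\dots,\rho_{h+1})$ of these counts with $\sum_j\rho_j\ge R$. Take $\mathbf 1[w_j=\rho_j]$ as the $j$-th table. Then $F$ is the indicator of the required assignments. Apply Corollary 3.5 and Theorem 4.1. ∎
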